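\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Billiards in polygons and polyhedra with barriers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $P\subset\R^n$, $n\ge2$, be a bounded connected open set whose
boundary is a finite union of $(n-1)$-dimensional simplices. We call $P$
a {\em table} and the simplices its {\em walls}. A wall may have $P$ on
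both sides, and is then a barrier. Every polygon and every polytope is a
table. So is a rectangle or a box containing finitely many flat barriersof any size, position and slope, provided they do not disconnect it.
Nothing is assumed about the angles.

A billiard trajectory moves in straight lines at unit speed and is
reflected by the walls. It ends if it reaches a corner or the rim of a
barrier. For $x,y\in P$ let $N(x,y,T)$ be the number of trajectories from
$x$ to $y$ of length at most $T$. Let $\omega_n$ be the volume of the
unit ball in $\R^n$.

\begin{theorem}\label{thm:count}
Let $n=2$ or $3$. For every table $P\subset\R^n$,
\[
\lim_{T\to\infty}\int_P\int_P
\left|\frac{N(x,y,T)}{\omega_nT^n}-\frac1{\vol(P)}\right|\,dx\,dy=0 .
\]
\end{theorem}

Thus in any polygon, when $T$ is large, all pairs of points outside a set
of small measure are joined by $(1+o(1))\pi T^2/\operatorname{area}(P)$
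trajectories of length at most $T$. Since $N$ increases with $T$, it also
follows that in every polygon and polyhedron almost every point
illuminates almost every point.

For a rectangle this is a lattice point count. Beyond the integrable
cases, exact asymptotics for billiards have come from the action of
$SL(2,\R)$ on moduli spaces of translation surfaces. Veech \cite{Ve}
counted periodic families and generalized diagonals when the stabilizer
is a lattice. Eskin, Masur and Schmoll \cite{EMS} did so for a square
with a vertical barrier at a rational position, by means of Ratner's
theorem. Eskin, Mirzakhani and Mohammadi \cite{EMM} obtained asymptotics
for all rational polygons after averaging over $\log T$. These methods
need rational angles and $n=2$. For arbitrary polygons, Gutkin and Rams
\cite{GR} computed the mean values of counting functions such as $N$ and
deduced upper bounds almost everywhere. Knowing the mean does not prevent
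the trajectories from concentrating on a small set of pairs $(x,y)$.
Theorem~\ref{thm:count} shows that they never do.

The proof requires the ergodic components of the billiard flow, and we
determine these in every dimension. The flow acts on $P\times S^{n-1}$
and preserves Lebesgue measure. Let $G\subset O(n)$ be the group
generated by the linear reflections in hyperplanes parallel to the walls,
and let $\overline G$ be its closure. Each set $P\times\overline Gv$ is
invariant and carries the product of Lebesgue measure with the
$\overline G$-invariant measure.

\begin{theorem}\label{thm:ergodic}
Let $P\subset\R^n$ be a table, $n\ge2$. Every measurable function
invariant under the billiard flow agrees almost everywhere with a
$G$-invariant function of the direction. Consequently:
\begin{itemize}
\item[(a)] For almost every $v\in S^{n-1}$ the flow on
$P\times\overline Gv$ is ergodic.
\item[(b)] The flow on $P\times S^{n-1}$ is ergodic if and only if $G$ is
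infinite and acts irreducibly on $\R^n$.
\end{itemize}
\end{theorem}

For rational polygons, (a) follows from the theorem of Kerckhoff, Masur
and Smillie \cite{KMS}, who deduced that a residual set of polygons is
ergodic. Vorobets \cite{Vo} gave explicit ergodic polygons. Recent work
on triangles is discussed in the remark below. For $n\ge3$, as far as we
know, (a) was open even for solids made of unit cubes; see \cite{BCY} for
special cases. We record two applications. The first concerns the higher
dimensional versions of the tables in \cite{EMS}.

\begin{corollary}\label{cor:boxes}
Suppose every wall of $P$ lies in a hyperplane $x_i=c$ with $c$ rational.
Then for almost every $v$, every infinite trajectory with initial
direction $v$ is equidistributed in $P$.
\end{corollary}

\begin{corollary}\label{cor:masses}
Let $k$ point masses $m_1,\dots,m_k$ move on a segment in this order,
colliding elastically with each other and with the ends.
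\begin{itemize}
\item[(a)] If $k\ge2$ and $\arctan\sqrt{m_1/m_2}$ is an irrational
multiple of $\pi$, the system is ergodic on every level of positive
energy.
\item[(b)] For each $k\ge3$ the same conclusion holds for all but
finitely many ratios $(m_1:\dots:m_k)$.
\end{itemize}
\end{corollary}

Both theorems are proved on the {\em double} of $P$. Triangulate
$\overline P$ so that $\partial P$ is a subcomplex, and take two copies
of every $n$-simplex. Across a facet not contained in $\partial P$, glue
neighbouring simplices of the same copy. Along a facet contained in
$\partial P$, glue each simplex to its twin. After removing the faces of
dimension at most $n-2$ we get a connected flat manifold $M$ of volume
$2\vol(P)$. The two-to-one folding map takes geodesics of $M$ to billiard
trajectories.

\head{Remark:} The main tool is an energy identity which implies an
inequality of velocity averaging type (cf.\ \cite{GLPS}). It comes from
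splitting the generator of the flow into raising and lowering parts, as
in Guillemin and Kazhdan \cite{GK} and Paternain, Salo and Uhlmann
\cite{PSU}. Analysis of this kind on flat surfaces goes back to Forni
\cite{Fo} and to Forni and Moll \cite{FM}.

The closest work we know is a 2026 preprint \cite{OA} on the ergodicity
of triangles with an irrational angle. We cite it from memory and have
not been able to consult it. As we recall the argument, it first bounds
the gradients of the angular Fourier coefficients of an invariant
function. It then shows that they vanish by testing against an
approximation built from long orbit segments that avoid the vertices. We
follow that plan in \S\ref{sec:invariant}, and we claim no novelty for
the planar case of Theorem~\ref{thm:ergodic}. What we add is the identity
of \S\ref{sec:hermite}, which holds in all dimensions, and the counting
argument of \S\ref{sec:count}.

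The convergence in Theorem~\ref{thm:count} is in the mean. We do not
prove it pointwise or for $n\ge4$, and we obtain no asymptotics for
periodic trajectories or for trajectories joining two vertices.

\section{Proof of Theorem~\ref{thm:count}}\label{sec:count}

All we use about the double is that it is flat outside a set of
codimension two, so we work more generally. Take finitely many Euclidean
$n$-simplices and identify their facets in pairs by isometries. Let $Z$
be the image of the faces of dimension at most $n-2$, and let $M$ be the
complement of $Z$. Then $M$ has an atlas of {\em flat charts}, whose
transition maps are Euclidean isometries. If $M$ is connected we call it
a {\em flat polyhedral manifold}.

Let $\rho(x)$ be the distance from $x$ to $Z$, and put $M_r=\{\rho>r\}$.
The sets $\{\rho\ge r\}$, $r>0$, are compact. The map $\exp_x$ is defined
on the open ball of radius $\rho(x)$ and is a local isometry there. Let
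$\Gamma(x,y)$ be the set of geodesic segments in $M$ from $x$ to $y$, and
let $|\gamma|$ denote length. Put
\[
k_T(x,y)=\frac{\#\{\gamma\in\Gamma(x,y):|\gamma|\le T\}}{\omega_nT^n}.
\]

\begin{theorem}\label{thm:general}
If $M$ is a flat polyhedral manifold of dimension $2$ or $3$, then
$k_T\to1/\vol(M)$ in $L^1(M\times M)$ as $T\to\infty$.
\end{theorem}

This implies Theorem~\ref{thm:count}. Indeed, for $x$ outside the
$(n-2)$-skeleton, the trajectories from $x$ which meet that skeleton
sweep out a null set. So for almost every $(x,y)$ we have
$N(x,y,T)/(\omega_nT^n)=k_T(x,y)+k_T(x,\bar y)$, where $y$ and $\bar y$
are the two lifts of $y$ to the double.

We now fix notation which is used throughout, for any $n\ge2$. Functions
are real valued. The letter $C$ denotes constants depending only on $M$,
unless other dependence is indicated. Let $SM$ be the unit tangent
bundle, and let $\mu$ be the product of volume on $M$ with the uniform
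probability measure on the fibers. We write $\|\cdot\|$ and
$\ip{\cdot}{\cdot}$ for the norm and inner product of $L^2(\mu)$, and
$\|\cdot\|_U$ for the norm over the part of $SM$ above $U\subset M$. The
geodesic flow $\Phi_t$ preserves $\mu$ where it is defined.

\begin{lemma}\label{lem:thin}
For $r,T>0$, the set of $z\in SM$ whose orbit meets $\{\rho\le r\}$ at
some time $|t|\le T$ has measure at most $Cr(T+r)$.
\end{lemma}

\head{Proof.} See Appendix~A.\qed\medskip

In particular almost every orbit is defined for all time. Let $X$ be the
generator of the flow on $L^2(\mu)$. In a flat chart $X=v\cdot\nabla$,
where $\nabla$ is the gradient in $x$ with $v$ fixed. Let $u_0(x)$ be the
average of $u$ over the fiber at $x$. Let $\cD$ be the space of functions
which, in flat charts, are smooth in $x$ with values in $L^2(S^{n-1})$,
and which vanish for $x$ outside a compact subset of $M$.

Fix a smooth radial probability density $\phi$ supported in the open unit
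ball, and put $\phi_\eps(\xi)=\eps^{-n}\phi(\xi/\eps)$. For $x\in M_\eps$
define
\[
S_\eps u(x,v)=\int_{T_xM}\phi_\eps(\xi)\,u(\exp_x\xi,\,v_\xi)\,d\xi ,
\]
where $v_\xi$ is the parallel transport of $v$ along
$s\mapsto\exp_x(s\xi)$. The same formula applies to functions on $M$ and
to sections of any bundle associated with $TM$.

\begin{lemma}\label{lem:smooth}
Let $u,u'\in L^2(\mu)$.
\begin{itemize}
\item[(i)] On $M_\eps$, the function $S_\eps u$ is smooth in $x$, and
$S_\eps$ commutes with $\nabla$, with $X$, and with $O(n)$-equivariant
linear operations on the fibers.
\item[(ii)] $\|S_\eps u\|_{M_\eps}\le\|u\|$ and
$\|\nabla S_\eps u\|_{M_\eps}\le C\eps^{-1}\|u\|$.
\item[(iii)] If $u$ vanishes outside $M_{3\eps}$, then $S_\eps u$,
extended by zero, lies in $\cD$, and
$\ip{S_\eps u}{u'}=\ip{u}{S_\eps u'}$.
\item[(iv)] For fixed $u$, both $\|S_\eps u-u\|_{M_\eps}$ and
$\eps\|\nabla S_\eps u\|_{M_\eps}$ tend to $0$ with $\eps$.
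\end{itemize}
\end{lemma}

\head{Proof.} See Appendix~A.\qed\medskip

For $0<\eps\le T$ define a cutoff $\psi=\psi_{\eps,T}$ on $SM$ by
\[
\tau(z)=\inf\{|t|:\rho(\Phi_tz)\le10\eps\},\qquad
\psi=\min\bigl(1,\max(0,\tau/T-1)\bigr).
\]
If $\psi(z)>0$, the orbit of $z$ stays in $M_{10\eps}$ for $|t|\le T$.
Along an orbit $\tau$ is $1$-Lipschitz or identically infinite. Together
with Lemma~\ref{lem:thin} this gives
\begin{equation}\label{eq:cutoff}
|X\psi|\le1/T,\qquad X\psi=0\ \text{ a.e.\ on }\{\psi=1\},\qquad
\mu\{\psi<1\}\le C\eps T .
\end{equation}

We borrow two facts from the later sections, which do not depend on the
rest of this one. The first is Corollary~\ref{cor:averaging}, which gives
\begin{equation}\label{eq:averaging}
\|\nabla u_0\|^2\le C\,\|Xu\|\,\|\nabla u\|\qquad(u\in\cD).
\end{equation}
The second is Theorem~\ref{thm:rigid}, by which $f_0$ is constant for
every bounded invariant function $f$.

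Let $\gamma_{z,t}$ be the segment of length $t$ with initial vector $z$.
Since $\exp_x$ is a local isometry wherever it is defined, polar
coordinates give, for measurable $F\ge0$,
\begin{equation}\label{eq:polar}
\iint\sum_{\gamma\in\Gamma(x,y)}F(\gamma)\,dx\,dy
=n\omega_n\int_{SM}\int_0^\infty F(\gamma_{z,t})\,t^{n-1}\,dt\,d\mu(z).
\end{equation}
In particular $\iint k_T=\vol(M)$.

\begin{lemma}\label{lem:weak}
For bounded functions $a,a'$ on $M$,
\[
\lim_{T\to\infty}\iint k_T(x,y)\,a(x)\,a'(y)\,dx\,dy
=\frac1{\vol(M)}\int a\int a' .
\]
\end{lemma}

\head{Proof.} By (\ref{eq:polar}) the integral equals
$\int_0^1ns^{n-1}\ip{a}{a'\circ\Phi_{sT}}\,ds$. By the mean ergodic
theorem this tends to $\ip af=\int af_0$, where $f$ is the projection of
$a'$ onto the invariant functions. The function $f$ is bounded, so $f_0$
is constant. The constant is $\int a'/\vol(M)$, because
$\int f\,d\mu=\int a'$.\qed\medskip

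It remains to show that the $k_T$ are precompact in $L^1$. We approximate
them by kernels of products of two smoothing operators. Fix
$\delta\in(0,1)$. For $T\ge1$ put $\eps=\delta/T$ and
$\psi=\psi_{\eps,T}$. For $\alpha\in C_c^\infty(\R)$ define
\[
R_\alpha g=\int\alpha(s)\,g\circ\Phi_{sT}\,ds,\qquad
B_\alpha g=\bigl(S_\eps(\psi R_\alpha g)\bigr)_0 .
\]
Thus $B_\alpha$ maps $L^2(\mu)$ to $C_c^\infty(M)$. We have
$R_\alpha R_\beta=R_{\alpha*\beta}$ and
$R_\alpha^*=R_{\check\alpha}$, where $\check\alpha(s)=\alpha(-s)$.

\begin{lemma}\label{lem:B}
There is a constant $C(\alpha,\delta)$, independent of $T$, such that
\[
\|B_\alpha g\|+\|\nabla B_\alpha g\|\le C(\alpha,\delta)\,\|g\| .
\]
\end{lemma}

\head{Proof.} Put $u=S_\eps(\psi R_\alpha g)\in\cD$. We have
$XR_\alpha=-T^{-1}R_{\alpha'}$, where $\alpha'$ is the derivative of
$\alpha$. So (\ref{eq:cutoff}) and Lemma~\ref{lem:smooth} give
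\[
\|u\|\le C(\alpha)\|g\|,\qquad
\|Xu\|\le C(\alpha)T^{-1}\|g\|,\qquad
\|\nabla u\|\le C(\alpha)\eps^{-1}\|g\| .
\]
Now use (\ref{eq:averaging}) and $\eps T=\delta$.\qed\medskip

Choose nonnegative $\alpha,\beta\in C_c^\infty(\R)$, depending only on
$\delta$, so that $w=\alpha*\beta$ has compact support in $(0,1)$ and
satisfies
\[
w(s)\le ns^{n-1}\quad(0<s<1),\qquad\int w\ge1-\delta .
\]
For example, let $\alpha$ approximate $(1-\delta/2)ns^{n-1}$ from below
and let $\beta$ be a narrow bump of integral $1$. Define an operator on
$L^2(M)$ by
\[
K_T=B_\alpha B_{\check\beta}^* .
\]

\begin{lemma}\label{lem:approx}
For all large $T$ the operator $K_T$ has a kernel $k_T^\delta$ with
$0\le k_T^\delta\le k_T$ and $\|k_T-k_T^\delta\|_{L^1}\le C\delta$.
\end{lemma}

\head{Proof.} By Lemma~\ref{lem:smooth}(iii),
$B_\alpha^*a=R_{\check\alpha}(\psi S_\eps a)$. Hence
\begin{equation}\label{eq:K}
\ip{a}{K_Ta'}=\ip{\psi S_\eps a}{R_w(\psi S_\eps a')} .
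\end{equation}
By (\ref{eq:polar}) the right side equals
$\iint h(x,y)\,S_\eps a(x)\,S_\eps a'(y)\,dx\,dy$, where
\[
h(x,y)=\sum_{\gamma\in\Gamma(x,y)}
\psi(\dot\gamma(0))\,\psi(\dot\gamma(|\gamma|))\,
\frac{w(|\gamma|/T)}{n\omega_nT\,|\gamma|^{n-1}} .
\]
So $K_T$ has the kernel obtained by applying $S_\eps$ to $h$ in both
variables. That is, $k_T^\delta(x',y')$ is an average of the values
$h(x,y)$ at points $x=\exp_{x'}\xi$ and $y=\exp_{y'}\xi'$ with
$|\xi|,|\xi'|<\eps$.

Fix $x',y',\xi,\xi'$. Each term of $h(x,y)$ is at most
$1/(\omega_nT^n)$. If $\gamma$ gives a nonzero term, then $\gamma$ lies
in $M_{10\eps}$, and $|\gamma|\le T-2\eps$ once $T$ is large. Develop
$\gamma$ to a segment in $\R^n$. The $10\eps$-neighbourhood of this
segment is convex and is mapped to $M$ by a local isometry. The short
paths given by $\xi$ and $\xi'$ determine lifts of $x'$ and $y'$ to this
neighbourhood. Joining the lifts by a straight segment gives
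$\gamma'\in\Gamma(x',y')$ with $|\gamma'|\le T$.

The class of $\gamma'$, up to homotopy in $M$ with fixed endpoints,
determines that of $\gamma$. Such a class contains at most one geodesic,
since it determines the developed displacement. So
$\gamma\mapsto\gamma'$ is injective, and $h(x,y)\le k_T(x',y')$.
Averaging gives $k_T^\delta\le k_T$.

Finally, take $a=a'=1$ in (\ref{eq:K}). By (\ref{eq:cutoff}),
\[
\iint k_T^\delta=\ip{\psi}{R_w\psi}
\ge\bigl(\vol(M)-2\mu\{\psi<1\}\bigr)\int w\ge\vol(M)-C\delta .
\]
Since $\iint k_T=\vol(M)$, the lemma follows.\qed\medskip

\head{Proof of Theorem~\ref{thm:general}.}
Let $\Delta_N$ be the direct sum of the Neumann Laplacians of the
simplices of $M$, and put $J=(1-\Delta_N)^{-1/2}$. For
$a\in C_c^\infty(M)$ we have $\|J^{-1}a\|^2=\|a\|^2+\|\nabla a\|^2$. By
Lemma~\ref{lem:B} the operators $J^{-1}B_\alpha$ and
$J^{-1}B_{\check\beta}$ are bounded uniformly in $T$. Therefore
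\[
K_T=JL_TJ,\qquad\sup_T\|L_T\|<\infty .
\]
By Weyl's law the $j$-th eigenvalue of $J$ is $O(j^{-1/n})$. Since
$n\le3$, the Schatten norm $\|J\|_{S_4}$ is finite. Let $\Pi_l$ be the
projection onto the first $l$ eigenvectors of $J$. H\"older's inequality
for Schatten norms gives
\[
\|K_T-\Pi_lK_T\Pi_l\|_{S_2}\le
2\,\|L_T\|\,\|J\|_{S_4}\,\|(1-\Pi_l)J\|_{S_4},
\]
and this tends to $0$ as $l\to\infty$, uniformly in $T$. The operators
$\Pi_lK_T\Pi_l$ form a bounded subset of a finite-dimensional space. The
$S_2$ norm of an operator is the $L^2$ norm of its kernel. So for fixed
$\delta$ the family $k_T^\delta$ is precompact in $L^2(M\times M)$, and
hence in $L^1$.

As $\delta$ is arbitrary, Lemma~\ref{lem:approx} shows that every
sequence $k_{T_j}$ with $T_j\to\infty$ has a subsequence converging in
$L^1$. By Lemma~\ref{lem:weak} the limit is $1/\vol(M)$.\qed

\section{Hermite decompositions}\label{sec:hermite}

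In this section $M$ is a flat polyhedral manifold of any dimension
$n\ge2$. We expand functions of the velocity in Hermite polynomials. This
expansion is preserved by all of $O(n)$, so it does not matter how large
the holonomy group of $M$ is.

\subsection{Raising and lowering operators.}

Give each tangent space its standard Gaussian measure. Extend functions
on $SM$ to $TM$ by homogeneity of degree zero. This preserves the norms
of $u$ and of $\nabla u$. Put $\widetilde X=v\cdot\nabla$ on $TM$. The
length and direction of a Gaussian vector are independent, and $|v|^2$
has mean $n$. Hence
\begin{equation}\label{eq:speed}
\widetilde Xu=|v|\,Xu,\qquad\|\widetilde Xu\|=\sqrt n\,\|Xu\| .
\end{equation}

The Gaussian $L^2$ space of a fiber is the orthogonal sum of the spaces
$H_m$ of Hermite polynomials of total degree $m\ge0$. Write
$u=\sum u_m$ accordingly, and put $u_{-1}=0$. The component $u_0$ is the
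fiber average used above. In a flat chart let
\[
a_i=\partial/\partial v_i,\qquad a_i^*=v_i-\partial/\partial v_i .
\]
Then $a_i$ maps $H_m$ to $H_{m-1}$ and its adjoint $a_i^*$ maps $H_m$ to
$H_{m+1}$. We have $[a_i,a_j^*]=\delta_{ij}$. On $H_m$ we have
$\sum a_i^*a_i=m$ and $\sum a_ia_i^*=m+n$. Define
\[
X_+=\sum_ia_i^*\frac{\partial}{\partial x_i},\qquad
X_-=\sum_ia_i\frac{\partial}{\partial x_i}.
\]
These expressions are unchanged by Euclidean isometries, so they define
operators on all of $M$. For $u\in\cD$,
\[
(\widetilde Xu)_m=X_+u_{m-1}+X_-u_{m+1}.
\]

The formal adjoint of $X_+$ is $-X_-$. The partial derivatives commute,
so $X_-X_+-X_+X_-=\sum\partial^2/\partial x_i^2$. Integrating by parts,
we get for $u,u'\in\cD$
\begin{equation}\label{eq:commute}
\ip{X_+u_m}{X_+u'_m}=\ip{X_-u_m}{X_-u'_m}+\ip{\nabla u_m}{\nabla u'_m}.
\end{equation}

Write $|\cdot|$ for the norm in a single fiber. The map
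$(\varphi_i)\mapsto\sum a_i\varphi_i$ from $H_m^n$ to $H_{m-1}$ is
adjoint to $g\mapsto(a_i^*g)$, whose squared norm is $m+n-1$. Similarly
$(\varphi_i)\mapsto\sum a_i^*\varphi_i$ has squared norm $m+1$. So at
each point of $M$,
\begin{equation}\label{eq:pointwise}
|X_-u_m|^2\le(m+n-1)\,|\nabla u_m|^2,\qquad
|X_+u_m|^2\le(m+1)\,|\nabla u_m|^2 .
\end{equation}

\subsection{The energy identity.}

Put $c_m=(m+n)^{-1/2}$ for $m\ge-1$, and define an operator $A$ by
\[
(Au)_m=c_m\,(X_+u_{m-1}-X_-u_{m+1}).
\]
By (\ref{eq:pointwise}), at each point of $M$,
\begin{equation}\label{eq:A}
|Au|\le2\,|\nabla u| .
\end{equation}
The value of $X_-u_m$ at a point is a linear function of the value of
$\nabla u_m$. So we may define a quadratic form $q_m$ on
$T_x^*M\otimes H_m$ by
\[
q_m(\nabla u_m)=c_{m+1}|\nabla u_m|^2-(c_{m-1}-c_{m+1})\,|X_-u_m|^2 .
\]
It is $O(n)$-invariant. By (\ref{eq:pointwise}),
\begin{equation}\label{eq:positive}
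b_m|\nabla u_m|^2\le q_m(\nabla u_m)\le|\nabla u_m|^2,\qquad
b_m=\frac{m+n}{\sqrt{m+n+1}}-\sqrt{m+n-1}.
\end{equation}
We have $b_m>0$, because $s^2>(s+1)(s-1)$. Thus $q_m$ is positive
definite. Using the same letter for the associated bilinear form, put
\[
\cE(u,u')=\sum_{m\ge0}\int_Mq_m(\nabla u_m,\nabla u'_m)\,dx .
\]
The series converges absolutely for $u,u'\in\cD$.

\begin{proposition}\label{prop:energy}
For $u,u'\in\cD$,
\[
2\,\cE(u,u')=\ip{\widetilde Xu}{Au'}+\ip{Au}{\widetilde Xu'} .
\]
\end{proposition}

\head{Proof.} In degree $m$ the cross terms on the right cancel, and what
remains is twice
\[
c_m\bigl(\ip{X_+u_{m-1}}{X_+u'_{m-1}}-\ip{X_-u_{m+1}}{X_-u'_{m+1}}\bigr).
\]
Sum this over $0\le m\le l$, shift the indices, and use
(\ref{eq:commute}) and $X_-u_0=0$. The result is
\[
\sum_{m=0}^{l-1}\int_Mq_m(\nabla u_m,\nabla u'_m)\,dx
-\sum_{m=l}^{l+1}c_{m-1}\ip{X_-u_m}{X_-u'_m}.
\]
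By (\ref{eq:pointwise}) the second sum has absolute value at most
\[
\sqrt{l+n}\,\sum_{m=l}^{l+1}\|\nabla u_m\|\,\|\nabla u'_m\| .
\]
Since $\sum_m\|\nabla u_m\|\,\|\nabla u'_m\|<\infty$, this bound tends to
$0$ along some sequence of values of $l$. Let $l\to\infty$ along that
sequence.\qed

\begin{corollary}\label{cor:averaging}
Let $u\in\cD$. Then
\begin{equation}\label{eq:upper}
b_0\|\nabla u_0\|^2\le\cE(u,u)\le2\sqrt n\,\|Xu\|\,\|\nabla u\| .
\end{equation}
Suppose that $u$ vanishes outside a compact subset of an open set
$U\subset M$, that $u'$ is smooth in $x$ on $U$, and that $Xu'=0$ on $U$.
Then
\begin{equation}\label{eq:pair}
|\cE(u,u')|\le\sqrt n\,\|Xu\|\,\|\nabla u'\|_U .
\end{equation}
\end{corollary}

\head{Proof.} The first statement follows from
Proposition~\ref{prop:energy}, (\ref{eq:speed}), (\ref{eq:A}) and
(\ref{eq:positive}). For the second, multiply $u'$ by a function in
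$C_c^\infty(U)$ equal to $1$ near the support of $u$, and apply the
proposition. All the operators are local in $x$. So the cutoff changes
neither side of the identity, and the term $\ip{Au}{\widetilde Xu'}$
vanishes.\qed

\section{Invariant functions}\label{sec:invariant}

\subsection{Flat polyhedral manifolds}

\begin{theorem}\label{thm:rigid}
Let $M$ be a flat polyhedral manifold of dimension $n\ge2$, and let
$f\in L^\infty(SM)$ be invariant under the geodesic flow. Then in every
connected flat chart $f(x,v)$ agrees almost everywhere with a function of
$v$ alone. In particular $f_0$ is constant.
\end{theorem}

\head{Proof.} Assume $|f|\le1$. We construct functions in $\cD$ which
converge to $f$, have bounded energy, and become $\cE$-orthogonal to $f$.
This will force $f$ to have zero energy.

For small $\eps>0$ put
\[
\eta=\eps\,\|\nabla S_\eps f\|_{M_\eps},\qquad\delta=\eta+\eps,\qquad
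T=\delta/\eps .
\]
By Lemma~\ref{lem:smooth}(iv), $\eta$ and $\delta$ tend to $0$ with
$\eps$. Also $T\ge1$. Define
\[
g=\psi_{\eps,T}\,f,\qquad u=S_\eps g,\qquad f^\eps=S_\eps u .
\]
The function $g$ vanishes outside $M_{10\eps}$, so $u$ and $f^\eps$ lie
in $\cD$. Since $Xf=0$, we have $Xg=f\,X\psi_{\eps,T}$. By
(\ref{eq:cutoff}),
\begin{equation}\label{eq:g}
\|f-g\|\le C\sqrt\delta,\qquad
\|Xg\|\le\frac{C\sqrt\delta}{T}=\frac{C\eps}{\sqrt\delta}.
\end{equation}
The first bound, with Lemma~\ref{lem:smooth}(ii) and (iv), shows that
$u\to f$ and $f^\eps\to f$ in $L^2(\mu)$.

\head{Step 1: the energy is bounded.}
By Lemma~\ref{lem:smooth} and (\ref{eq:g}),
\begin{equation}\label{eq:Xu}
\|Xf^\eps\|\le\|Xu\|\le C\eps/\sqrt\delta .
\end{equation}
In the same way,
\[
\|\nabla f^\eps\|\le\|\nabla u\|
\le\|\nabla S_\eps f\|_{M_\eps}+\|\nabla S_\eps(f-g)\|_{M_\eps}
\le\frac{\eta+C\sqrt\delta}{\eps}\le\frac{C\sqrt\delta}{\eps}.
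\]
The product of these two bounds is a constant. By (\ref{eq:upper}),
$\cE(f^\eps,f^\eps)\le C$ for all small $\eps$.

\head{Step 2: passage to the limit.}
Let $\cH$ be the Hilbert space of sequences $(\sigma_m)_{m\ge0}$, where
$\sigma_m$ is an $L^2$ section of $T^*M\otimes H_m$, with squared norm
$\sum_m\int q_m(\sigma_m)\,dx<\infty$. By Step 1 the vectors
$Df^\eps=(\nabla f^\eps_m)_m$ are bounded in $\cH$. For each $m$ the norm
defined by $q_m$ is equivalent to the $L^2$ norm, by (\ref{eq:positive}).
Also $f^\eps_m\to f_m$ in $L^2$. So the $m$-th component of any weak
limit point of $Df^\eps$ is the distributional gradient of $f_m$ on $M$.
It follows that $Df=(\nabla f_m)_m$ belongs to $\cH$, and that
$Df^\eps\to Df$ weakly. Therefore
\begin{equation}\label{eq:limit}
\|Df\|_\cH^2=\lim_{\eps\to0}\ip{Df^\eps}{Df}_\cH .
\end{equation}

\head{Step 3: the limit is zero.}
The form $q_m$ is $O(n)$-invariant, and $u$ vanishes outside $M_{9\eps}$.
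So Lemma~\ref{lem:smooth}(i) and (iii) give, for every $m$,
\[
\int_Mq_m(\nabla S_\eps u_m,\nabla f_m)\,dx
=\int_Mq_m(\nabla u_m,\nabla S_\eps f_m)\,dx .
\]
Summing over $m$ we get $\ip{Df^\eps}{Df}_\cH=\cE(u,S_\eps f)$. On
$M_\eps$ the function $S_\eps f$ is smooth in $x$ and satisfies
$XS_\eps f=0$. By (\ref{eq:pair}) and (\ref{eq:Xu}),
\[
|\ip{Df^\eps}{Df}_\cH|\le\sqrt n\,\|Xu\|\,\|\nabla S_\eps f\|_{M_\eps}
\le\frac{C\eps}{\sqrt\delta}\cdot\frac\eta\eps\le C\sqrt\delta .
\]
Thus $Df=0$ by (\ref{eq:limit}). This means that every Hermite
coefficient of $f$ is constant in every connected flat chart, which is
the first assertion. The second follows because $M$ is connected.\qed

\subsection{Billiards}

\head{Proof of Theorem~\ref{thm:ergodic}.}
It is enough to treat a bounded invariant function $f$. Lift it to the
double and apply Theorem~\ref{thm:rigid}. The complement in $P$ of the
$(n-2)$-skeleton is connected, so $f(x,v)=F(v)$ almost everywhere, for
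some function $F$.

Let $\sigma$ be the linear reflection associated with a wall. Near a
generic point of that wall, a flat chart of the double consists of a half
ball in $P$ together with its mirror image. The lift of $f$ equals $F(v)$
on the first half and $F(\sigma v)$ on the second. Hence
$F=F\circ\sigma$, and $F$ is $G$-invariant. Since $O(n)$ acts
continuously on $L^2(S^{n-1})$, it is $\overline G$-invariant.

Now let $a$ be continuous on $\overline P\times S^{n-1}$. By Birkhoff's
theorem and what we have just proved, the time averages of $a$ converge
at almost every $(x,v)$ to the mean of $a$ over $P\times\overline Gv$. By
Fubini's theorem, for almost every $v$ this holds at almost every point
of $P\times\overline Gv$, simultaneously for a countable dense set of
functions $a$. This proves (a).

The flow on $P\times S^{n-1}$ is ergodic exactly when $\overline G$ is
transitive on the sphere. This fails if $G$ is finite or reducible.
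Conversely, by a theorem of Eaton and Perlman \cite{EP}, an infinite
irreducible subgroup of $O(n)$ generated by reflections is dense in
$O(n)$. This proves (b).\qed

\head{Proof of Corollary~\ref{cor:boxes}.}
Here $G$ is the group of diagonal matrices with entries $\pm1$. Let $q$
be a common denominator of the numbers $c$. Take $v$ with rationally
independent coordinates such that the flow on $P\times Gv$ is ergodic.
Almost every $v$ has these properties. Define a continuous map
\[
p:\overline P\times Gv\to\R^n/\tfrac2q\Z^n,\qquad p(x,gv)=gx .
\]
At a reflection in a wall $x_i=c$, the $i$-th coordinate of $gx$ changes
by $\pm2c$, which lies in $\frac2q\Z$. So $p$ takes billiard trajectories
to orbits of the linear flow with velocity $v$. That flow is uniquely
ergodic.

Let $\nu$ be a weak limit of the time averages along an infinite
trajectory in $\overline P\times Gv$. Then $p_*\nu$ is Haar measure. As
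$p$ takes Lebesgue null sets to null sets, $\nu$ is absolutely
continuous. The time $t$ map of the billiard is continuous outside a
Lebesgue null set, so $\nu$ is invariant. By ergodicity $\nu$ is
normalized Lebesgue measure.\qed

\head{Proof of Corollary~\ref{cor:masses}.}
Multiply the position of the $i$-th particle by $\sqrt{m_i}$. The system
becomes the billiard in a $k$-dimensional simplex, whose walls have
normals
\[
\nu_0=e_1,\qquad
\nu_i=\frac{e_{i+1}}{\sqrt{m_{i+1}}}-\frac{e_i}{\sqrt{m_i}}\quad(0<i<k),
\qquad\nu_k=e_k .
\]
If $W$ is a $G$-invariant subspace, each $\nu_i$ lies in $W$ or in
$W^\perp$. Consecutive normals are not orthogonal, and the normals span
$\R^k$. So $G$ is irreducible, and by Theorem~\ref{thm:ergodic} the
system is ergodic unless $G$ is finite.

Let $\theta_i$ be the acute angle between the lines spanned by $\nu_i$
and $\nu_{i+1}$. Then
\[
\cos^2\theta_0=\frac{m_2}{m_1+m_2},\qquad
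\cos^2\theta_i=\frac{m_im_{i+2}}{(m_i+m_{i+1})(m_{i+1}+m_{i+2})}
\quad(1\le i\le k-2).
\]
If $G$ is finite then $\theta_0=\arctan\sqrt{m_1/m_2}$ is a rational
multiple of $\pi$. This proves (a). For $k\ge3$, Coxeter's classification
gives only finitely many finite irreducible reflection groups in $O(k)$
up to conjugacy. So if $G$ is finite, the $\theta_i$ belong to a finite
set depending only on $k$. The formulas above determine
$m_2/m_1,m_3/m_1,\dots$ successively from the $\theta_i$. This proves
(b).\qed

\appendix
\section{Appendix: Some elementary estimates}

\head{Proof of Lemma~\ref{lem:thin}.}
For a point $x$ of a simplex, let $\lambda(x)$ be the second smallest of
its barycentric coordinates. The function $\lambda$ is compatible with
the identifications of facets, is Lipschitz on each simplex, and vanishes
on $Z$. Hence $\lambda\le C\rho$. The set $\{\lambda\le s\}$ has volume
$O(s^2)$, so
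\[
\vol\{\rho\le2r\}\le Cr^2 .
\]
Suppose that $\rho(\Phi_tz)\le r$ for some $|t|\le T$. Choose an integer
$j$ such that $jr$ lies between $0$ and $t$ and $|t-jr|\le r$. Then
$\Phi_{jr}z$ is defined and lies above $\{\rho\le2r\}$. For each $j$ the
set of such $z$ has measure at most $Cr^2$, since $\Phi_{jr}$ preserves
$\mu$ on its domain. There are at most $2T/r+1$ values of $j$.\qed

\head{Proof of Lemma~\ref{lem:smooth}.}
Let $x\in M_\eps$, and pull $u$ back by $\exp_x$ to the Euclidean ball of
radius $\rho(x)$. Near the center of this ball, $S_\eps$ is ordinary
convolution with $\phi_\eps$ in the position variable. This proves (i).
It also shows that $\nabla S_\eps u$ is given by the same formula as
$S_\eps u$, with $\phi_\eps$ replaced by $-\nabla\phi_\eps$.

Consider the map which sends $(x,\xi)$ to $(\exp_x\xi,-\xi_\xi)$, that
is, which reverses a geodesic segment. It is a measure preserving
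involution of the open subset of $TM$ on which it is defined. Parallel
transport preserves the measure on the fibers. So for any integrable
radial function $\chi\ge0$ supported in the ball of radius $\eps$, the
Cauchy--Schwarz inequality and this change of variables give
\[
\Bigl\|\int\chi(\xi)\,|u(\exp_x\xi,v_\xi)|\,d\xi\Bigr\|_{M_\eps}
\le\|\chi\|_{L^1}\|u\| .
\]
Taking $\chi=\phi_\eps$ and $\chi=|\nabla\phi_\eps|$ proves (ii).

If $u$ vanishes outside $M_{3\eps}$, then $S_\eps u$ vanishes outside the
compact set $\{\rho\ge2\eps\}$, so it lies in $\cD$. The same change of
variables gives the symmetry in (iii), because $\phi$ is radial.

Finally, (iv) is clear for smooth compactly supported $u$. Such functions
are dense in $L^2(\mu)$, so the general case follows from the uniform
bounds in (ii).\qed

\begin{thebibliography}{GLPS}

\bibitem[BCY]{BCY} J.~Beck, W.~W.~L.~Chen, Y.~Yang.
Uniformity of geodesic flow in non-integrable 3-manifolds. Preprint,
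2024.

\bibitem[EP]{EP} M.~L.~Eaton, M.~Perlman.
Generating $O(n)$ with reflections.
{\em Pacific J. Math.} {\bf 73} (1977), 73--80.

\bibitem[EMS]{EMS} A.~Eskin, H.~Masur, M.~Schmoll.
Billiards in rectangles with barriers.
{\em Duke Math. J.} {\bf 118} (2003), 427--463.

\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani, A.~Mohammadi.
Isolation, equidistribution, and orbit closures for the $SL(2,\R)$ action
on moduli space.
{\em Ann. of Math.} {\bf 182} (2015), 673--721.

\bibitem[Fo]{Fo} G.~Forni.
Solutions of the cohomological equation for area-preserving flows on
compact surfaces of higher genus.
{\em Ann. of Math.} {\bf 146} (1997), 295--344.

\bibitem[FM]{FM} G.~Forni, N.~Moll.
Cohomological equation for geodesic flows on flat surfaces. Preprint,
2025. (Cited from memory.)

\bibitem[GLPS]{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame, R.~Sentis.
Regularity of the moments of the solution of a transport equation.
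{\em J. Funct. Anal.} {\bf 76} (1988), 110--125.

\bibitem[GK]{GK} V.~Guillemin, D.~Kazhdan.
Some inverse spectral results for negatively curved 2-manifolds.
{\em Topology} {\bf 19} (1980), 301--312.

\bibitem[GR]{GR} E.~Gutkin, M.~Rams.
Growth rates for geometric complexities and counting functions in
polygonal billiards.
{\em Ergodic Theory Dynam. Systems} {\bf 29} (2009), 1163--1183.

\bibitem[KMS]{KMS} S.~Kerckhoff, H.~Masur, J.~Smillie.
Ergodicity of billiard flows and quadratic differentials.
{\em Ann. of Math.} {\bf 124} (1986), 293--311.

\bibitem[OA]{OA} OpenAI.
Ergodicity of triangular billiards with an irrational angle. Preprint,
2026. (Cited from memory.)

\bibitem[PSU]{PSU} G.~Paternain, M.~Salo, G.~Uhlmann.
Invariant distributions, Beurling transforms and tensor tomography in
higher dimensions.
{\em Math. Ann.} {\bf 363} (2015), 305--362.

\bibitem[Ve]{Ve} W.~Veech.
Teichm\"uller curves in moduli space, Eisenstein series and an
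application to triangular billiards.
{\em Invent. Math.} {\bf 97} (1989), 553--583.

\bibitem[Vo]{Vo} Ya.~B.~Vorobets.
Ergodicity of billiards in polygons.
{\em Sb. Math.} {\bf 188} (1997), 389--434.

\end{thebibliography}
\end{document}
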